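# Slope stability of symmetric powers characterises constant scalar curvature Kähler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ross and Thomas proved that a polarised manifold with a constant scalar curvature Kähler (cscK) metric satisfies a slope inequality for each subscheme. The converse is false. We obtain necessary and sufficient slope criteria by using prime divisors over the symmetric powers of the manifold. The slope inequalities for these divisors are equivalent to K-semistability, and a uniform version is equivalent to the existence of a cscK metric, with no hypothesis on automorphisms. Explicit surfaces show that neither a bounded number of symmetric powers nor a bounded number of valuations on the manifold itself suffices. The latter answers a question of Boucksom and Jonsson.

## 1. Introduction

Throughout, $(X,L)$ is a polarised complex projective manifold of dimension $n\ge2$.

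### Previous results

Ross and Thomas [RT06, RT07] proved that if $c_1(L)$ contains a cscK metric, then $\mu_c(\mathcal I_Z)\le\mu(X)$ for every subscheme $Z$ and every $c$ up to its Seshadri constant. K-semistability already implies these inequalities. They do not imply K-semistability [PR09].

The strongest known results use more complicated test objects. Building on Chen–Cheng [CC21] and Li [Li22], Boucksom–Jonsson [BJ25] and Darvas–Zhang [DZ25] characterised the existence of cscK metrics by strengthened forms of K-stability. Trusiani [Tr26] characterised it by uniform K-stability relative to automorphisms. These criteria involve all test configurations, or arbitrary finite convex combinations of divisorial valuations [BJ23].

For anticanonically polarised Fano manifolds, one prime divisor at a time suffices [Fu19, Li17]. Dervan and Legendre [DL23] extended the invariant of a single divisor to all polarisations. The resulting *valuative stability* is expected to be weaker than K-stability, and [DL23] shows this for the torus-equivariant version. Boucksom and Jonsson ask, in the introductions of [BJ23] and [BJ25], whether combinations of a bounded number of valuations suffice.

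### New results

Let $(Y,H)$ be a polarised klt variety of dimension $d$, and let $F$ be a prime divisor on a smooth birational model $Y'\to Y$. We suppress pullbacks. Let $T(F)=\sup\{x: H-xF\text{ is big}\}$. For $0<x<T(F)$ put
$$a_0(x)=\frac{\operatorname{vol}(H-xF)}{d!},\qquad a_1(x)=-\frac{K_{Y'}\cdot\langle (H-xF)^{d-1}\rangle}{2(d-1)!},$$
where $\langle\cdot\rangle$ is the positive intersection product. When $H-xF$ is ample, these are the coefficients used by Ross and Thomas. We use their slope formula, integrated up to $T(F)$:
$$\mu(F)=\frac{\int_0^{T(F)}\left(a_1+\frac12a_0'\right)dx}{\int_0^{T(F)}a_0\,dx},\qquad \mu(Y)=-\frac{d\,K_Y\cdot H^{d-1}}{2H^d}.$$
We also put $S(F)=S_H(F)=(H^d)^{-1}\int_0^\infty\operatorname{vol}(H-xF)\,dx$.

Let $X^{(N)}=X^N/\mathfrak S_N$, polarised by the descent $L^{(N)}$ of $L^{\boxtimes N}$. Its slope is $N\mu(X)$. For a test configuration, write $M^{\rm NA}$ for the non-Archimedean Mabuchi functional and $\|\cdot\|=I^{\rm NA}-J^{\rm NA}$ for the minimum norm [BHJ17].

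**Theorem A.** *$(X,L)$ is K-semistable if and only if*
$$\mu(F)\le N\mu(X)\quad\text{for all }N\ge1\text{ and all prime divisors }F\text{ over }X^{(N)}.$$
*More generally, let $a\ge0$. Then $M^{\rm NA}\ge-a\|\cdot\|$ on all normal ample test configurations if and only if $\mu(F)\le N\mu(X)+a/2$ for all $N$ and $F$.*

In particular, the inequalities $\mu(F)\le N\mu(X)$ imply all those of Ross and Thomas.

For the uniform version, fix a maximal torus $\mathbb T\subset\operatorname{Aut}^0(X,L)/\mathbb C^\times$. Linearise it on a multiple of $L$ so that the Duistermaat–Heckman measure has barycentre $0$. Put
$$\mathcal D=\{k^{-1}\operatorname{div}(s):\ k>0,\ 0\ne s\in H^0(X,kL)^{\mathbb T}\}.$$
For $D\in\mathcal D$, let $D^{(N)}$ be the descent of $D^{\boxtimes N}=\sum_j\mathrm{pr}_j^*D$. For $F$ over $X^{(N)}$, define
$$j(F)=\max\Big\{0,\ \sup_{D\in\mathcal D}\operatorname{ord}_F(D^{(N)})-S(F)\Big\}.$$
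When $N=1$ and $\mathbb T$ is trivial, this is Fujita's norm $T(F)-S(F)$.

**Theorem B.** *The following are equivalent.*

1. *The class $c_1(L)$ contains a cscK metric.*
2. *There is $\varepsilon>0$ such that, for all $N$ and all prime divisors $F$ over $X^{(N)}$,*
$$\mu(F)\le N\mu(X)-\varepsilon\,\frac{j(F)}{2S(F)}.$$
3. *The same holds for all $N$ and all $F$ invariant under the diagonal action of $\mathbb T$.*

The next theorem shows that symmetric powers of unbounded order are needed. The invariant $\beta$ and the energy $\|\nu\|$ of a divisorial measure are recalled in §2.

**Theorem C.** *For every $r\ge1$ there is a smooth polarised surface $(X,L)$, with $K_X$ ample, such that:*

1. *a reduced curve strictly destabilises $(X,L)$ in the sense of Ross–Thomas, so $(X,L)$ is not K-semistable;*
2. *$\beta(\nu)\ge\frac14\|\nu\|$ for every divisorial measure $\nu$ with at most $r$ atoms;*
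3. *$\mu(F)<N\mu(X)$ for every prime divisor $F$ over $X^{(N)}$ with $N\le r$.*

Thus uniform valuative stability does not imply K-semistability, and the Boucksom–Jonsson question has a negative answer already for surfaces.

The main new step is Theorem 3.1, which approximates a convex combination of valuations on $X$ by one valuation on $X^{(N)}$. Theorems A and B use the results of [CC21, Li22, Tr26] as inputs. Theorems 3.1 and C do not. Large symmetric powers also appear, with different invariants, in Berman's probabilistic approach to Kähler–Einstein metrics [Be13].

## 2. Preliminaries

### Divisorial measures

A divisorial valuation is $v=c\operatorname{ord}_F$ with $c\in\mathbb Q_{\ge0}$. The case $c=0$ is the trivial valuation. The log discrepancy $A$ and the invariants $S$ and $j$ extend homogeneously to such $v$.

Let $v_1,\dots,v_r$ be distinct divisorial valuations on $(Y,H)$, and let $t\in\mathbb R^r$. Filter $H^0(Y,kH)$ by
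$$\chi_t(s)=\min_i\,(v_i(s)+kt_i).$$
Let $E_H(t)$ be the limit of $k^{-1}$ times the mean jumping number.

On a smooth model containing the relevant prime divisors, put
$$D_\lambda=\sum_F\max\Big\{0,\max_{i:\,v_i=c_i\operatorname{ord}_F,\ c_i>0}\frac{\lambda-t_i}{c_i}\Big\}F .$$
Let $t_0=t_i$ if some $v_i$ is trivial, and $t_0=\infty$ otherwise. For any $\lambda_0<\min t_i$,
$$E_H(t)=\lambda_0+\frac1{H^d}\int_{\lambda_0}^{t_0}\operatorname{vol}(H-D_\lambda)\,d\lambda.\tag{2.1}$$

The volume function is locally Lipschitz. On the big cone it is $C^1$, with differential $d\langle\,\cdot^{\,d-1}\rangle$ [BFJ09]. The coefficients of $D_\lambda$ are convex in $\lambda$ and vanish at $\lambda_0$, so $H-D_\lambda$ lies on the boundary of the big cone for at most one $\lambda$. Hence the integrand is differentiable at a given $(H,t)$ for all but finitely many $\lambda$. By dominated convergence, **$E_H(t)$ is jointly differentiable, and (2.1) may be differentiated under the integral sign.**

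We write $\nabla_\theta$ for the derivative in $H$ in the direction $\theta$. We use the following known facts for polarised manifolds.

**(F1)** [BJ23; BJ25, Proposition 4.7]. The function $E_H$ is concave, and $E_H(t+c\mathbf 1)=E_H(t)+c$. A *divisorial measure* is $\nu=\sum m_i\delta_{v_i}$ with $m_i>0$ and $\sum m_i=1$. Its energy
$$\|\nu\|_H=\max_t\,\big(E_H(t)-m\cdot t\big)$$
is $C^1$ and homogeneous of degree one in $H$. One defines
$$\operatorname{Ent}(\nu)=\sum m_iA(v_i),\qquad \beta(\nu)=\operatorname{Ent}(\nu)+\nabla_{K}\|\nu\|_H .$$

The maximum exists because $E_H(t)-\min t_i$ is bounded. At a maximiser $t$,
$$\frac{\partial E_H}{\partial t_i}(t)=m_i,\qquad \nabla_\theta\|\nu\|_H=\nabla_\theta E_H(t).\tag{2.2}$$
The second identity holds because $H'\mapsto\|\nu\|_{H'}-E_{H'}(t)$ is minimal at $H$.

**(F2)** [BHJ17, BJ23]. Let $(\mathcal X,\mathcal L)$ be a normal ample test configuration with central fibre $\sum b_iY_i$. Let $v_i$ be the restriction of $b_i^{-1}\operatorname{ord}_{Y_i}$ to the function field of the manifold, and let $m_i=b_i(\mathcal L^d\cdot Y_i)/H^d\in\mathbb Q$. In divisible degrees, the filtration of the test configuration is $\chi_t$ for some $t$. The measure $\nu=\sum m_i\delta_{v_i}$ satisfies
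$$M^{\rm NA}=\beta(\nu),\qquad I^{\rm NA}-J^{\rm NA}=\|\nu\|=E(t)-m\cdot t.$$
K-semistability is equivalent to $M^{\rm NA}\ge0$ for all such test configurations.

**(F3)** [Tr26, Corollary A; Li22, Proposition 6.3]. Let $\nu$ be the Monge–Ampère measure of a finite-energy non-Archimedean potential; every divisorial measure is of this form. There are test configurations whose measures satisfy $\nu_i\to\nu$ weakly on the Berkovich space, $\|\nu_i\|\to\|\nu\|$, and $\beta(\nu_i)\to\beta(\nu)$.

**(F4)** [Tr26, Theorem C, with trivial weights]. Let $J^{\rm NA}_{\mathbb T}$ be the infimum of $J^{\rm NA}$ over all twists by $\mathbb T$. If $M^{\rm NA}\ge\varepsilon J^{\rm NA}_{\mathbb T}$ on all $\mathbb T$-equivariant normal ample test configurations, for some $\varepsilon>0$, then a cscK metric exists. (The hypothesis forces the Futaki invariant to vanish on $\mathbb T$, so the extremal metric given by that theorem is cscK.)

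### Slopes and symmetric powers

For a prime divisor $F$ over a polarised klt variety, put $\beta(F)=A(F)+\nabla_{K_Y}S_H(F)$. Up to normalisation, this is the invariant of [DL23].

**Lemma 2.1.** $\beta(F)=2S(F)\big(\mu(Y)-\mu(F)\big)$.

*Proof.* Put $V=H^d$. The divisor $K_{Y'}-K_Y-(A(F)-1)F$ is supported on exceptional primes other than $F$. Adding a positive multiple of such a prime does not change $\operatorname{vol}(H-xF)$, so these primes contribute nothing to $a_1$. Also,
$$\int_0^{T(F)} d\,\langle(H-xF)^{d-1}\rangle\cdot F\,dx=V.$$
Therefore
$$-2VS(F)\mu(F)=\int_0^{T(F)}\nabla_{K_Y}\operatorname{vol}(H-xF)\,dx+(A(F)-1)V+V.$$
The integral equals $\nabla_{K_Y}(VS(F))=V\nabla_{K_Y}S(F)-2\mu(Y)VS(F)$. ∎

Since $n\ge2$, the quotient $q:X^N\to X^{(N)}$ is étale in codimension one. So $X^{(N)}$ is klt and $q^*K_{X^{(N)}}=K_{X^N}$. The extensions to $X^N$ of a nontrivial divisorial valuation $w$ on $X^{(N)}$ form one $\mathfrak S_N$-orbit. Let $\nu_w$ be the uniform probability measure on this orbit. The next lemma is in the spirit of [DP23].

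**Lemma 2.2.** *We have $A(w)=\operatorname{Ent}(\nu_w)$. For $H$ ample on $X^{(N)}$,*
$$S_H(w)=E_{q^*H}(0)=\|\nu_w\|_{q^*H},$$
*where $E$ is formed using the orbit. Consequently $\beta(w)=\beta(\nu_w)$.*

*Proof.* The first statement is the ramification formula for log discrepancies.

For the second, assume $w=\operatorname{ord}_F$. Normalise a smooth model containing $F$ in $\mathbb C(X^N)$. The sections with value at least $k\lambda$ at every extension of $w$ are the sections of the pullback of $k(H-\lambda F)$. Finite pullback multiplies all volumes by the degree, so $S_H(w)=E_{q^*H}(0)$.

By concavity and symmetry, the maximum in (F1) is attained at a constant vector, hence at $t=0$. ∎

## 3. Approximating a measure by one valuation

Fix a divisorial measure $\nu=\sum_{i=1}^r m_i\delta_{v_i}$ on $X$ with rational weights, other than the trivial Dirac mass.

For a word $a\in\{1,\dots,r\}^N$, let $w_a=v_{a_1}\otimes\dots\otimes v_{a_N}$ be the product valuation on $X^N$. If $v_i=c_i\operatorname{ord}_{F_i}$, this is the monomial valuation with weights $c_{a_j}$ along the divisors $\mathrm{pr}_j^*F_{a_j}$. It is divisorial, and $A(w_a)=\sum_jA(v_{a_j})$. On tensor products of spaces of sections it induces the tensor product filtration.

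Take $N$ with all $Nm_i$ integral. Let $\Omega$ be the set of words in which each $i$ occurs exactly $Nm_i$ times. The valuations $w_a$ with $a\in\Omega$ form one orbit. Let $w_N$ be their common restriction to $X^{(N)}$. Then
$$A(w_N)=N\operatorname{Ent}(\nu),\qquad w_N(D^{(N)})=N\int v(D)\,d\nu(v).\tag{3.1}$$

**Theorem 3.1.** *As $N\to\infty$, we have $S(w_N)/N\to\|\nu\|$ and $\beta(w_N)/N\to\beta(\nu)$.*

Write $R_k=H^0(X,kL)$ and $E=E_L$. Fix a maximiser $t$ in (F1), and a constant $C_0$ with $v_i\le C_0k$ on $R_k\setminus\{0\}$.

Let $\mathcal E_H(\tau)$, for $\tau\in\mathbb R^\Omega$, be the function (2.1) for the family $(w_a)_{a\in\Omega}$ on $X^N$. Put $\chi_\Omega=\min_{a\in\Omega}w_a$. By Lemma 2.2,
$$S_N:=S(w_N)=\mathcal E_{L^{\boxtimes N}}(0).$$
Replacing one factor of $w_a$ by another $v_i$, or by the trivial valuation, changes its values on $R_k^{\otimes N}$ by at most $C_0k$.

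### Step 1. The energy

We prove
$$N\|\nu\|\le S_N\le N\|\nu\|+rC_0\sqrt N.\tag{3.2}$$
The lower bound follows from $\chi_\Omega+kN\,m\cdot t\ge\chi_t^{\otimes N}$.

For the upper bound we use a counting principle. Let $\chi$ filter a finite-dimensional vector space, and let $(\ell_\alpha)$ be a basis of the dual space. Suppose that $\ell_\alpha(s)\ne0$ implies $\chi(s)\le b_\alpha$. Then
$$\dim\{\chi\ge\lambda\}\le\#\{\alpha:b_\alpha\ge\lambda\}.$$
Hence the mean jumping number of $\chi$ is at most the mean of the $b_\alpha$.

In $R_k^*$ we have
$$\{\chi_t>\lambda\}^\perp=\sum_i\{v_i>\lambda-kt_i\}^\perp.$$
Build a basis adapted to this increasing flag, choosing each new vector from one of the summands. We obtain a basis $(\ell_\alpha)$, labels $i(\alpha)$ and numbers $c_\alpha$ such that

- $\ell_\alpha(s)\ne0$ implies $v_{i(\alpha)}(s)\le c_\alpha$;
- the numbers $c_\alpha+kt_{i(\alpha)}$ are the jumping numbers of $\chi_t$.

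Let $m_i^{(k)}$ be the proportion of labels equal to $i$. Apply the counting principle to $\chi_{t'}$. It shows that any limit point $m'$ of $m^{(k)}$ satisfies
$$E(t')\le E(t)+m'\cdot(t'-t)\quad\text{for all }t'.$$
By (2.2), $m'=m$. Thus $m^{(k)}\to m$, and the mean of $c_\alpha/k$ tends to $E(t)-m\cdot t=\|\nu\|$.

Now suppose $(\ell_{\alpha_1}\otimes\dots\otimes\ell_{\alpha_N})(s)\ne0$. Then $w_a(s)\le\sum_jc_{\alpha_j}$ for the word $a=(i(\alpha_j))_j$. This word can be moved into $\Omega$ by changing at most
$$\delta(a)=\sum_i\big|\#\{j:a_j=i\}-Nm_i\big|$$
letters. Hence $\chi_\Omega(s)\le\sum_jc_{\alpha_j}+C_0k\,\delta(a)$.

By the variance bound for a binomial distribution, the mean of $\delta(a)$ over all $(\alpha_1,\dots,\alpha_N)$ is at most $r\sqrt N+N\sum_i|m_i^{(k)}-m_i|$. Apply the counting principle and let $k\to\infty$. This proves (3.2).

Estimate (3.2) does not by itself control derivatives in the polarisation. The remaining steps do this using concave functions on one fixed convex body.

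### Step 2. Derivatives and concave transforms

Fix a very ample class $\theta$ on $X$. Choose a general smooth $\Theta\in|\theta|$, so that $v_i(\Theta)=0$ for all $i$, and an admissible flag beginning with $\Theta$. Let $\Delta\subset\mathbb R^n$ be the Okounkov body of $L$.

On $X^N$ use the lexicographic product flag. Its first divisor is $\Theta\times X^{N-1}$. The body of $L^{\boxtimes N}$ is $\Delta\times\Delta'$, where $\Delta'=\Delta^{N-1}$.

We recall the concave transform of Boucksom and Chen [BC11]. For a linearly bounded multiplicative filtration $\chi$, let $\Delta^\lambda$ be the Okounkov body of the graded series $\{\chi\ge k\lambda\}$. The function $p\mapsto\sup\{\lambda:p\in\Delta^\lambda\}$ is bounded and concave. Its average is the limit of the normalised mean jumping numbers. We consider these functions on the interiors of the bodies, and write $\operatorname{av}$ for Lebesgue averages.

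Let $g$ be the transform of $\chi_t$, and $G(p,z)$ that of $\chi_\Omega$, with $p\in\Delta$ and $z\in\Delta'$. Put $G_z=G(\cdot,z)$.

Replace the first factor of each $w_a$ by the trivial valuation. The resulting filtration has subspaces of the form $R_k\otimes W$, so its transform is a function $G'(z)$ of $z$ alone. We have $G'(z)\le G(p,z)\le G'(z)+C_0$. Thus
$$\operatorname{osc}G_z\le C_0.\tag{3.3}$$

Put $\Delta_h=\Delta\cap\{p_1\ge h\}$. For a bounded concave function $u$ on $\operatorname{int}\Delta$, define
$$B(u)=-\frac d{dh}\Big|_{h=0^+}\operatorname{av}_{\Delta_h}u .$$
This is unchanged by adding a constant to $u$. To see that it exists, assume $u\ge1$. Then $I_h(u)=\int_{\Delta_h}u$ is log-concave in $h$ near $0$, by Brunn–Minkowski applied to the region under the graph of $u$. Consequently
$$\frac d{dh}\Big|_{0^+}\log I_h(u)=\sup_{h>0\text{ small}}\frac{\log I_h(u)-\log I_0(u)}h\tag{3.4}$$
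exists and is finite. The same holds for the constant function $1$, and $\operatorname{av}_{\Delta_h}u=I_h(u)/I_h(1)$. We also have
$$|\operatorname{av}_{\Delta_h}u-\operatorname{av}_\Delta u|\le C_\Delta\,h\operatorname{osc}u.\tag{3.5}$$

Let $h>0$ be small and rational. Multiplication by a power of the equation of $\Theta$ identifies sections of $k\big((L-h\theta)\boxtimes L^{\boxtimes(N-1)}\big)$ with the sections of $kL^{\boxtimes N}$ whose first valuation coordinate is at least $kh$. It preserves every $w_a$. So, up to translation and null sets, it truncates each body $\Delta^\lambda$ by $p_1\ge h$. Therefore
$$\mathcal E_{(L-h\theta)\boxtimes L^{\boxtimes(N-1)}}(0)=\operatorname{av}_{\Delta_h\times\Delta'}G,
\qquad\text{and likewise}\qquad E_{L-h\theta}(t)=\operatorname{av}_{\Delta_h}g.$$
Differentiate at $h=0$. Dominated convergence applies by (3.3) and (3.5). Using (2.2) and the symmetry of $\mathcal E$ in the $N$ factors, we get
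$$\frac1N\nabla_{\theta^{(N)}}S(w_N)=\operatorname{av}_{z\in\Delta'}B(G_z),\qquad \nabla_\theta\|\nu\|=B(g).\tag{3.6}$$

### Step 3. Most slices are close to $g$ modulo constants

For $\xi\in\mathbb R^n$, let $g^*(\xi)=\sup_{p'\in\operatorname{int}\Delta}(g(p')-\xi\cdot p')$. For a concave function $u$, define
$$\operatorname{Gap}(u)=\operatorname{av}_{p\in\Delta}\big[g^*(\nabla u(p))+\nabla u(p)\cdot p-g(p)\big].$$
The integrand is defined almost everywhere and is nonnegative. We claim that
$$\operatorname{av}_{z\in\Delta'}\operatorname{Gap}(G_z)\le \frac{S_N}N-\|\nu\|.\tag{3.7}$$

For rational $h>0$, put $H_h=(1+h)L\boxtimes L^{\boxtimes(N-1)}$. Filter its sections by
$$\chi^h=\min_{a\in\Omega}(w_a+kh\,t_{a_1}),$$
and let $G^h$ be the transform, defined on $(1+h)\Delta\times\Delta'$.

For $s\in R_k^{\otimes N}$ and $s'\in R_{kh}$, we have $\chi^h(s\cdot\mathrm{pr}_1^*s')\ge\chi_\Omega(s)+\chi_t(s')$. Hence
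$$G^h(p+hp',z)\ge G(p,z)+h\,g(p').$$
Whenever $p+h(p-p')\in\operatorname{int}\Delta$, it follows that
$$Q_h(p,z):=\frac{G^h((1+h)p,z)-G(p,z)}h\ \ge\ \frac{G_z(p+h(p-p'))-G_z(p)}h+g(p').$$
Taking $p'=p$ shows that $Q_h\ge g(p)$, a uniform lower bound. Letting $h\to0$ and then taking the supremum over $p'$ gives, almost everywhere,
$$\liminf_{h\to0}Q_h(p,z)\ge g^*(\nabla G_z(p))+\nabla G_z(p)\cdot p.$$

On the other hand,
$$\lim_{h\to0}\operatorname{av}Q_h=\frac d{dh}\Big|_{0}\mathcal E_{H_h}\big((ht_{a_1})_{a\in\Omega}\big)=\frac{S_N}N+m\cdot t.$$
Indeed, the derivative in the direction $\mathrm{pr}_1^*L$ is $S_N/N$, by symmetry and homogeneity. The gradient in $\tau$ at $0$ is the uniform probability vector on $\Omega$, by symmetry and translation equivariance. Finally, the mean of $t_{a_1}$ over $\Omega$ is $m\cdot t$.

Apply Fatou's lemma and subtract $\operatorname{av}g=E(t)$. This proves (3.7).

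### Step 4. Compactness

Let $\mathcal K$ be the set of concave functions $\operatorname{int}\Delta\to[1,1+C_0]$. It is compact for locally uniform convergence, and it does not depend on $N$. On $\mathcal K$ the following hold.

- $B$ is bounded, by (3.5). It is upper semicontinuous, because (3.4) is a supremum of continuous functions of $u$.
- $\operatorname{Gap}$ is lower semicontinuous. This follows from Fatou's lemma, since $g^*$ is continuous and the gradients of a convergent sequence of concave functions converge almost everywhere.
- If $\operatorname{Gap}(u)=0$, then $\nabla u(p)$ is a supergradient of $g$ at almost every $p$. So $u-g$ is constant and $B(u)=B(g)$.

Fix $\eta>0$. On the compact set $\{B\ge B(g)+\eta\}$, the function $\operatorname{Gap}$ is therefore bounded below by a positive constant. So there is $C_\eta$ with
$$B(u)\le B(g)+\eta+C_\eta\operatorname{Gap}(u)\qquad(u\in\mathcal K).$$
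By (3.3), this applies to each $G_z$ after adding a constant. Combining (3.2), (3.6) and (3.7), and letting $\eta\to0$, gives
$$\limsup_{N\to\infty}\frac1N\nabla_{\theta^{(N)}}S(w_N)\le\nabla_\theta\|\nu\|.$$

Apply this to $\theta=cL+K_X$ and to $\theta=cL-K_X$, with $c\gg0$. The derivatives in the direction of the polarisation are $S_N$ and $\|\nu\|$, and $S_N/N\to\|\nu\|$. Hence
$$N^{-1}\nabla_{K_{X^{(N)}}}S(w_N)\to\nabla_{K_X}\|\nu\|.$$
Together with (3.1), this proves Theorem 3.1. ∎

## 4. The slope inequalities are sufficient

**Theorem A, "if".** By Lemma 2.1, the hypothesis says that $\beta+aS\ge0$ for all divisorial valuations on all $X^{(N)}$. Let $\nu$ be the measure of a test configuration. If $\nu$ is trivial there is nothing to prove. Otherwise, Theorem 3.1 gives $\beta(\nu)+a\|\nu\|\ge0$. Now apply (F2). ∎

**Theorem B, (3)⇒(1).** By Lemma 2.1, the hypothesis is $\beta\ge\varepsilon j$ on invariant valuations. Take a $\mathbb T$-equivariant normal ample test configuration, with data $\nu$ and $\chi_t$ as in (F2). We may assume that $\nu$ is nontrivial.

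The $v_i$ are $\mathbb T$-invariant, so $w_N$ is too. By (3.1) and Theorem 3.1,
$$\beta(\nu)\ge\varepsilon\Big(\int v(D)\,d\nu-\|\nu\|\Big)\qquad(D\in\mathcal D).$$
Suppose $0\ne s\in R_k$ is invariant and $\chi_t(s)\ge k\lambda$. Then $D=k^{-1}\operatorname{div}(s)$ satisfies $v_i(D)\ge\lambda-t_i$ for all $i$. Hence
$$M^{\rm NA}\ge\varepsilon(\lambda-E(t)).\tag{4.1}$$

Let $Q$ be the closed convex hull of the points $(\alpha/k,\lambda)$ for which some nonzero $s\in R_k$ of weight $\alpha$ has $\chi_t(s)\ge k\lambda$. The filtration is finitely generated. So $Q$ is a rational polyhedron, and each of its rational points is realised by a product of generators.

The projection of $Q$ is the moment polytope, whose interior contains the barycentre $0$. Let $\lambda_1=\max\{\lambda:(0,\lambda)\in Q\}$. Then (4.1) holds with $\lambda=\lambda_1$. A supporting hyperplane at $(0,\lambda_1)$ gives a rational $\xi$ with
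$$\max_{(\alpha,\lambda)\in Q}\big(\lambda+\langle\alpha,\xi\rangle\big)=\lambda_1.$$

Twist the test configuration by $\xi$. The maximal normalised jumping number becomes $\lambda_1$. The mean remains $E(t)$, because the barycentre is $0$. So this twist has $J^{\rm NA}=\lambda_1-E(t)$. Thus $M^{\rm NA}\ge\varepsilon J^{\rm NA}_{\mathbb T}$, and (F4) gives a cscK metric. ∎

The implication (2)⇒(3) is trivial.

## 5. The slope inequalities are necessary

We need constants that are independent of $N$. We obtain them from products of twisted cscK metrics; compare [Zh20] in the Fano case.

Normalise $dd^c$ by $dd^c\log|f|^2=[f=0]$. Fix a Hermitian metric $h_0$ on $L$ with Kähler curvature form $\omega$. Write $\mathrm{MA}(\varphi)=\omega_\varphi^n/L^n$. Let $\mathsf E$ be the Monge–Ampère energy and $M$ the Mabuchi functional, both zero at $0$.

For a smooth closed real $(1,1)$-form $\vartheta$, define $J_\vartheta$ by $J_\vartheta(0)=0$ and
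$$\delta J_\vartheta=\int\delta\varphi\,(\operatorname{tr}_{\omega_\varphi}\vartheta-\bar\vartheta)\,\mathrm{MA}(\varphi),$$
where $\bar\vartheta$ is the mean of the trace. Then
$$J_\omega=I-J=\mathsf E(\varphi)-\int\varphi\,\mathrm{MA}(\varphi),\qquad J_{\vartheta+dd^c\psi}=J_\vartheta+\int\psi\,\big(\mathrm{MA}(\varphi)-\mathrm{MA}(0)\big).\tag{5.1}$$
On $X^N$, a superscript $\boxtimes N$ denotes the sum of the pullbacks from the factors.

**Lemma 5.1.** *Let $\omega$ and $\vartheta\ge0$ be invariant under a compact torus, possibly trivial. If $M+J_\vartheta\ge-C$ on invariant Kähler potentials on $X$, then $M+J_{\vartheta^{\boxtimes N}}\ge-NC$ on all Kähler potentials on $X^N$.*

*Proof.* Let $\eta>0$ and $\vartheta'=\vartheta+\eta\omega$. Then $M+J_{\vartheta'}\ge\eta(I-J)-C$ on invariant potentials. By Chen–Cheng [CC21, §4], this coercivity gives a smooth solution of
$$\operatorname{Scal}(\omega_\varphi)-\operatorname{tr}_{\omega_\varphi}\vartheta'=\text{constant}.$$
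Coercivity on invariant potentials suffices here. The twisting forms along their continuity path are Kähler, so the solutions are unique [BB17] and hence invariant.

The potential $\varphi^{\boxtimes N}$ solves the corresponding equation on $X^N$. By convexity it minimises the twisted Mabuchi functional [BB17]. The minimum value is $N(M+J_{\vartheta'})(\varphi)\ge-NC$. Let $\eta\to0$. ∎

We also use the slope formulas of [BHJ19]. Let $(\mathcal X,\mathcal L)\to\mathbb C$ be a normal ample test configuration, with coordinate $\zeta$ on the base. A smooth positive circle-invariant metric on $\mathcal L$ gives a ray of potentials $\Phi_y$, where $y=-\log|\zeta|^2$. Along this ray,
$$M(\Phi_y)/y\to\beta(\nu),\qquad (I-J)(\Phi_y)/y\to\|\nu\|.\tag{5.2}$$

### Theorem A, "only if"

Assume $M^{\rm NA}\ge-a\|\cdot\|$, and fix $a'>a$. We first show that $M+a'J_\omega$ is bounded below. This is the standard geodesic ray argument; compare [TZ26, Corollary 2.3].

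Suppose the functional tends to $-\infty$ along potentials $\varphi_i$ with $\mathsf E(\varphi_i)=0$. Then $d_1(0,\varphi_i)\to\infty$. On the finite-energy space, the functional is lower semicontinuous and geodesically convex, and its sublevel sets meet closed balls in compact sets [BDL17]. Hence the geodesic segments from $0$ to $\varphi_i$ subconverge to a unit-speed ray on which $\mathsf E=0$ and $M+a'J_\omega\le0$.

By [Li22], a ray with finite Mabuchi slope comes from a finite-energy non-Archimedean potential. If $\nu$ is its Monge–Ampère measure, the slope of $M$ is at least $\beta(\nu)$, and the slope of $J_\omega$ is $\|\nu\|$. The ray is nontrivial, so $\|\nu\|>0$. Thus $\beta(\nu)\le-a'\|\nu\|<-a\|\nu\|$. By (F3), this contradicts the hypothesis.

Now apply Lemma 5.1 with $\vartheta=a'\omega$. By (5.2), $\beta+a'\|\cdot\|\ge0$ for all test configurations of $X^N$. By (F3), the same holds for all divisorial measures on $X^N$. Let $a'\downarrow a$ and apply Lemmas 2.2 and 2.1. ∎

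### Theorem B, (1)⇒(2)

Take $h_0$ invariant under the compact torus in $\mathbb T$, and consider invariant potentials on $X$. Since a cscK metric exists, $M$ is $\mathbb T$-invariant and
$$M(\varphi)\ge\delta\inf_{\gamma\in\mathbb T}J_\omega(\gamma\cdot\varphi)-C\tag{5.3}$$
for some $\delta>0$ [AJL23, Theorem 1.1].

For $D=k^{-1}\operatorname{div}(s)\in\mathcal D$, put $\psi_D=k^{-1}\log|s|^2_{h_0^k}$, scaling $s$ so that $\sup\psi_D=0$. Define
$$\Lambda_D(\varphi)=J_\omega(\varphi)+\int\psi_D\,\mathrm{MA}(\varphi)=\mathsf E(\varphi)+\frac1k\int\log|s|^2_{(h_0e^{-\varphi})^k}\,\mathrm{MA}(\varphi).$$
Both terms on the right are unchanged when the metric $h_0e^{-\varphi}$ is pulled back by an element of $\mathbb T$. For the first term this is because the barycentre is $0$. For the second it is because $s$ is invariant.

**A bound on $X$.** We claim there are $\varepsilon>0$ and $C_1$, independent of $D$, such that
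$$M+\varepsilon\Lambda_D\ge-C_1\quad\text{on invariant potentials.}\tag{5.4}$$
By $\mathbb T$-invariance and (5.3), we may assume $J_\omega(\varphi)\le\delta^{-1}(M(\varphi)+C)+1$. Let $\mathsf H(\varphi)$ be the entropy of $\mathrm{MA}(\varphi)$ relative to $\mathrm{MA}(0)$. The Chen–Tian formula gives
$$\mathsf H\le M+C'(J_\omega+1).$$
By Tian's uniform integrability theorem, there are $\alpha>0$ and $C''$ such that $\int e^{-\alpha\psi}\mathrm{MA}(0)\le C''$ for all $\omega$-psh functions with $\sup\psi=0$. Jensen's inequality then gives
$$-\alpha\int\psi_D\,\mathrm{MA}(\varphi)\le\mathsf H(\varphi)+\log C''.$$
Since $J_\omega\ge0$, these estimates give $\Lambda_D\ge-bM-b'$, with $b>0$ and $b'$ independent of $D$. Take $\varepsilon=1/b$.

**A bound on $X^N$.** The smooth invariant $\omega$-psh functions $\psi_i=k^{-1}\log(e^{k\psi_D}+1/i)$ decrease to $\psi_D$. So (5.4) also holds with $\psi_i$ in place of $\psi_D$. Apply Lemma 5.1 with $\vartheta=\varepsilon(\omega+dd^c\psi_i)$, use (5.1), and let $i\to\infty$. For every Kähler potential $\Phi$ on $X^N$, we obtain
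$$M(\Phi)+\varepsilon(I-J)(\Phi)+\varepsilon\int\psi_D^{\boxtimes N}\,\mathrm{MA}(\Phi)\ge-NC_1.\tag{5.5}$$

**Passing to valuations.** Take a test configuration $\mathcal X$ of $X^N$, with the notation of (F2) and (5.2). Viewed on the fibres $\mathcal X_\zeta$, the measures $\mathrm{MA}(\Phi_y)$ converge weakly to a measure on $\mathcal X_0$. The limit has mass $m_i$ on $Y_i$ and charges no proper subvariety of $Y_i$.

Near a general point of $Y_i$, the rational map $\mathcal X\dashrightarrow X^N$ is regular, and
$$\psi_D^{\boxtimes N}\le v_i(D^{\boxtimes N})\log|\zeta|^2+O(1).$$
Also $\psi_D^{\boxtimes N}\le0$ everywhere. Exhausting the sets of general points by compact sets gives
$$\limsup_{y\to\infty}\frac1y\int\psi_D^{\boxtimes N}\,\mathrm{MA}(\Phi_y)\le-\int v(D^{\boxtimes N})\,d\nu.$$
So (5.2) and (5.5) imply
$$\beta(\nu)+\varepsilon\|\nu\|\ge\varepsilon\int v(D^{\boxtimes N})\,d\nu.$$

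The right side is weakly lower semicontinuous in $\nu$, since $v\mapsto v(D^{\boxtimes N})$ is continuous with values in $[0,\infty]$. By (F3), the inequality extends to all divisorial measures on $X^N$. Lemma 2.2 now gives
$$\beta(F)\ge\varepsilon\big(\operatorname{ord}_F(D^{(N)})-S(F)\big)$$
for all $N$, $F$ and $D$. Also $\beta(F)\ge0$ by Theorem A, since a cscK manifold is K-semistable. Hence $\beta(F)\ge\varepsilon j(F)$, which is (2) by Lemma 2.1. ∎

## 6. Proof of Theorem C

Panov and Ross [PR09] showed that exceptional curves of high arithmetic genus can destabilise a surface. We construct such a curve with many components, and show that no small set of valuations detects the instability.

We use one elementary inequality twice.

**Lemma 6.1.** *If $u:[0,b]\to[0,1]$ is continuous and convex with $u(0)=0$, then*
$$\int_0^b u(1-u)^{d-1}\ge c_d\int_0^b u,\qquad c_d=\frac2{d(d+1)}.$$

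*Proof.* By convexity, the pushforward of Lebesgue measure under $u$ has a nonincreasing density on $(0,1]$. The function $(1-y)^{d-1}$ is also nonincreasing. Apply Chebyshev's integral inequality to these two functions, with the probability measure $2y\,dy$ on $[0,1]$. ∎

### The surface

Fix an integer $\ell\ge4r$, and put $\kappa=10\ell+3$ and $e=19\ell+2$. Let $f(x_0,x_1,x_2)$ be a product of $19\ell+4$ general linear forms. Let
$$X=\{f+x_3f'=0\}\subset\mathbb P^3,$$
where $f'$ is a general form of degree $19\ell+3$. By Bertini, $X$ is smooth away from the plane curve $\{x_3=f=0\}$. It is smooth along that curve because $f'$ does not vanish at its nodes.

Let $\Gamma=\Gamma_1+\dots+\Gamma_\kappa$ consist of $\kappa$ of the lines of this curve. It has simple normal crossings. The class $K=K_X$ is $19\ell$ times the hyperplane class, and
$$K\cdot\Gamma_j=19\ell,\qquad\Gamma_j^2=-e,\qquad\Gamma_i\cdot\Gamma_j=1\ \ (i\ne j),\qquad\Gamma\cdot\Gamma_j=-9\ell.$$

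Put $L=K+2\Gamma$. Then $L\cdot\Gamma_j=\ell$, and $L$ is positive on all other curves. Moreover
$$V:=L^2=K^2+40\kappa\ell,\qquad K^2=361\ell^2(19\ell+4).$$
So $L$ is ample by the Nakai criterion. Put $\rho=2\kappa\ell/V$. Then $0<\rho<1/24$ and $K\cdot L=(1-\rho)V$.

### Proof of (1)

The class $L-\Gamma=(K+L)/2$ is ample, so the Seshadri constant of $\Gamma$ exceeds $1$. The Ross–Thomas quotient slope [RT06, §5.1] at $c=1$ is
$$\mu_1(\mathcal O_\Gamma)=\frac{3\,(2L\cdot\Gamma-K\cdot\Gamma-\Gamma^2)}{2\,(3L\cdot\Gamma-\Gamma^2)}=\frac{3(2-19+9)}{2(3+9)}=-1.$$
This is less than $\mu(X)=-1+\rho$. So $\Gamma$ strictly destabilises.

### Proof of (2)

Let $\nu$ have at most $r$ atoms $v_i$. Choose a maximiser $t$ in (F1) with $\min t_i=0$, and a smooth model $\pi:Y\to X$ as in (2.1). Let $\lambda_*$ be the smaller of $t_0$ and $\sup\{\lambda:L-D_\lambda\text{ is big}\}$.

For $0<\lambda<\lambda_*$, take the Zariski decomposition $L-D_\lambda=P+Z$, with $P$ nef. Put $W=D_\lambda+Z$, so that $L=P+W$. All integrals below are over $(0,\lambda_*)$.

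The differential of the volume at $L-D_\lambda$ is $2P$. Differentiating (2.1), and using (2.2) and homogeneity, gives
$$\operatorname{Ent}(\nu)=\frac2V\int\sum_{F\subset D_\lambda}A(F)\,P\cdot F,\qquad\|\nu\|=\nabla_L\|\nu\|=\frac2V\int P\cdot W,$$
$$\nabla_K\|\nu\|=\frac2V\int\big(P\cdot K-(1-\rho)P^2\big).$$
Here $F\subset D_\lambda$ means that $F$ has positive coefficient in $D_\lambda$. Since $K=L-2\Gamma$ and $\rho V=2L\cdot\Gamma$, it follows that
$$\frac V2\beta(\nu)=\int\Big(R+\frac12P\cdot W-\rho(V-P^2)\Big),\tag{6.1}$$
where
$$R=\sum_{F\subset D_\lambda}A(F)\,P\cdot F+\frac12P\cdot W+2\,\Gamma\cdot\pi_*W.$$

**Claim: $R\ge0$ for every $\lambda$.**

Let $n_j\ge0$ be the coefficient of $\Gamma_j$ in $\pi_*W$, and put
$$p_j=P\cdot\pi^*\Gamma_j=\ell-\Gamma_j\cdot\pi_*W\ge0.$$
Let $I$ be the set of $j$ such that $n_j>0$ and $v_i(\Gamma_j)>0$ for some $i$. No three of the lines meet, so $|I|\le2r$.

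Since $P$ is nef, the negativity lemma gives $W\ge\pi^*\pi_*W$. Hence $P\cdot W\ge\sum_j n_jp_j$.

If $n_j>0$, every component of $\pi^*\Gamma_j$ lies in $W$. The components not in $D_\lambda$ lie in $Z$, so they are orthogonal to $P$. Thus
$$p_j=\sum_{F\subset D_\lambda}\operatorname{ord}_F(\Gamma_j)\,P\cdot F\qquad\text{whenever }n_j>0.$$
In particular, $p_j=0$ if $n_j>0$ and $j\notin I$. The pair $(X,\Gamma)$ is log canonical, so $\operatorname{ord}_F(\Gamma)\le A(F)$. Together these facts give
$$R\ge\sum_{j\in I}\Big(1+\frac{n_j}2\Big)p_j+2\sum_{j=1}^\kappa(\ell-p_j).\tag{6.2}$$

Put $I'=\{j\in I:n_j<2\}$ and $\sigma=\sum_{j\in I'}n_j$. Then $\sigma\le4r\le\ell$. We bound the contribution of each index $j$ to (6.2).

- If $j\in I\setminus I'$, the coefficient of $p_j$ is nonnegative. The contribution is at least $2\ell\ge2\sigma$.
- If $j\notin I$ and $n_j>0$, then $p_j=0$. The contribution is $2\ell\ge2\sigma$.
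- If $n_j=0$, the contribution is $2\,\Gamma_j\cdot\pi_*W\ge2\sigma$, since $\Gamma_j$ meets every other line.
- If $j\in I'$, then $p_j\le\ell+en_j$. The contribution is at least $2\ell-p_j\ge-en_j$.

Summing,
$$R\ge\big(2(\kappa-2r)-e\big)\sigma=(\ell+4-4r)\,\sigma\ge0.$$
This proves the claim.

Now put $u=1-\sqrt{P^2/V}$. It vanishes at $\lambda=0$. It is convex in $\lambda$, because $\sqrt{\operatorname{vol}}$ is concave and monotone and the coefficients of $D_\lambda$ are convex. The Hodge index theorem gives $P\cdot L\ge V(1-u)$, so $P\cdot W\ge Vu(1-u)$. By Lemma 6.1 with $d=2$,
$$\int(V-P^2)\le2V\int u\le6\int P\cdot W.$$
Substituting in (6.1) yields $\beta(\nu)\ge(\frac12-6\rho)\|\nu\|\ge\frac14\|\nu\|$.

### Proof of (3)

Fix $N\le r$, and put $d=2N$ and $H=L^{(N)}$. For $F$ over $X^{(N)}$, write
$$\operatorname{vol}(H-xF)=H^d\,(1-u(x))^d\qquad(0\le x\le T(F)).$$
Then $u$ is convex, $u(0)=0$, and $S(F)=\int(1-u)^d$.

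Fujita's inequality $S(F)\le\frac d{d+1}T(F)$ holds for ample $H$; see [BlJ20, §3]. It gives
$$d\int u\ge T(F)-S(F)\ge S(F)/d.$$
By Lemma 6.1,
$$\int(1-u)^{d-1}=S(F)+\int u(1-u)^{d-1}\ge\Big(1+\frac{c_d}{d^2}\Big)S(F).$$

The class $K'=K_{X^{(N)}}$ is ample, with
$$\big(K'^{\,d}/H^d\big)^{1/d}=\gamma:=\sqrt{K^2/V},\qquad \nabla_{K'}\log H^d=d(1-\rho)\le d.$$
Superadditivity of $\operatorname{vol}^{1/d}$ gives
$$\nabla_{K'}\operatorname{vol}(H-xF)\ge d\,\gamma\,H^d(1-u)^{d-1}.$$
Therefore
$$\beta(F)\ge A(F)+d\Big(\gamma\Big(1+\frac{c_d}{d^2}\Big)-1\Big)S(F).$$

As $\ell\to\infty$, we have $\gamma\to1$. So for $\ell$ large in terms of $r$, the right side is positive for all $N\le r$ and all $F$. Lemma 2.1 gives (3). ∎
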